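\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[The congruence subgroup property in \(F_{4(-20)}\)]{On the congruence subgroup property of octonionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
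\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\begin{abstract}
We show that every lattice in the rank one Lie group \(F_{4(-20)}\) has the congruence subgroup property: the congruence kernel has order two. This disproves the rank one part of Serre's conjecture. As a consequence, a hyperbolic group can have the same profinite completion as a lattice of higher rank.
\end{abstract}

\maketitle

\section{Introduction}

In this article we solve the congruence subgroup problem for lattices in \(F_{4(-20)}\), the isometry group of the octonionic hyperbolic plane. These lattices are all arithmetic~\cite{Corlette, Gromov-Schoen}, so each of them comes from an algebraic group as in the following theorem.

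\begin{theorem} \label{thm:main}
Let \(k\) be a totally real number field and let \(\bG\) be a simple \(k\)-group of type \(F_4\) which has rank one at one real place and is anisotropic at all other real places. Then the congruence kernel of \(\bG\) is central and has order two.
\end{theorem}

The \emph{congruence kernel} is the kernel of the map from the profinite completion of \(\bG(\mathcal{O}_k)\) to its congruence completion. If it is finite, one says that \(\bG\) has the \emph{congruence subgroup property} (CSP). The theorem covers the non-uniform lattices, for which \(k = \Q\), as well as the uniform ones.

Serre conjectured that the congruence kernel of a simply-connected simple group is finite in higher rank and infinite in rank one, see~\cite{Serre} and \cite[Section~3.1]{PR-survey}. The rank one part holds for \(\operatorname{SL}_2\)~\cite{Serre} and for the arithmetic lattices of simplest type in \(\operatorname{SO}(n,1)\) and \(\SU(n,1)\), which have subgroups of finite index with positive first Betti number~\cite{Millson, Kazhdan}. Lattices in \(\operatorname{Sp}(n,1)\) for \(n \ge 2\) and in \(F_{4(-20)}\) have property~\((T)\) and are superrigid, so it has long been asked whether they might have CSP after all~\cite{Lubotzky}. To our knowledge, this was undecided for every lattice in \(F_{4(-20)}\), and no group of rank one was known to have finite congruence kernel. Theorem~\ref{thm:main} shows that the rank one part of the conjecture is false.

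It follows that the profinite completion detects much less of the geometry of these lattices than one might expect.

\begin{theorem} \label{thm:profinite}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \label{item:chevalley} For \(\bG\) as above, the profinite completion of an arithmetic subgroup of \(\bG\) is commensurable with the profinite completion of the Chevalley group \(F_4(\mathcal{O}_k)\).
\item \label{item:hyperbolic} There is a torsion-free linear hyperbolic group which has the same profinite completion as a non-uniform irreducible lattice in \(F_{4(4)} \times F_{4(4)}\).
\item \label{item:many} For every \(m\), there are \(m\) uniform lattices in \(F_{4(-20)}\) with isomorphic profinite completions, no two of which are abstractly commensurable.
\end{enumerate}
\end{theorem}

In particular, hyperbolicity is not a profinite property of finitely presented residually finite groups. Part~\ref{item:chevalley} removes the exception \(F_{4(-20)}\) from a recent result of Kammeyer~\cite[Theorem~6]{Kammeyer}. Lubotzky~\cite{Lubotzky} observed moreover that a uniform rank one lattice with CSP has hyperbolic quotients which are not residually finite. A first hyperbolic group that is not residually finite was constructed recently by unrelated methods~\cite{OpenAI}. We make no use of that result.

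\medskip
Kammeyer and Serafini~\cite{KS} compare global groups with a common adele group through the local-global principle for \emph{Brauer--Witt invariants}, and they assume CSP to carry the comparison over to profinite completions. In our setting, the Brauer--Witt invariants of \(\bG\) and of the pointwise stabilizers of rational geodesics vanish, so all these groups split over one and the same CM-field. This yields a dense net of Shimura curves and Shimura surfaces in the twistor space of the locally symmetric space. The reciprocity law on the net moves \(\bG(k)\) to a second copy of \(\bG(k)\) in the same adele group, and we lift this copy to the arithmetic completion \(\widehat{\bG}\) without knowing CSP.

The lifting is the main new step. It is possible because the net is simply connected, so that the Galois actions on the \'etale fundamental groups of its pieces fit together. Now a curve of the net has a compact centralizer of type \(A_3\), whose rational points are discrete in the finite adeles. The Galois action preserves the completed group of the curve, but it moves this discrete centralizer. So centralizers in \(\widehat{\bG}\) are as large as they would be in higher rank, and this forces the congruence kernel to be central.

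Several ingredients have a history. Piecing together a Galois action from Shimura curves is the strategy of Borovoi~\cite{Borovoi} and Milne~\cite{Milne-conjugation} for the conjugation of Shimura varieties. Stover~\cite{Stover} used Galois conjugation to compare profinite completions in the absence of CSP. The twistor space is a Griffiths--Schmid manifold, and the idea of looking for arithmetic in these non-algebraic manifolds is due to Carayol~\cite{Carayol} and Green--Griffiths--Kerr~\cite{GGK}. Our connectivity theorem adapts to analytic open sets the results of Tits~\cite{Tits-amalgams}, Abramenko~\cite{Abramenko}, and Devillers--M\"uhlherr~\cite{DM} on chambers in general position. Finally, centrality is deduced from large centralizers in work of Kneser~\cite{Kneser} and of Prasad--Rapinchuk~\cite{PR-kernel}, though our criterion is a different one.

\medskip
Section~\ref{section:preliminaries} fixes notation and states the known results we need. Section~\ref{section:twistor} describes the lines and planes in the twistor space, and Section~\ref{section:connectivity} proves that they form a simply connected geometry. The Galois action is constructed in Section~\ref{section:galois}. We prove Theorems~\ref{thm:main} and~\ref{thm:profinite} in Section~\ref{section:centrality}. Section~\ref{section:other} explains why the argument is special to type \(F_4\).

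\section{Preliminaries} \label{section:preliminaries}

Let \(k\) and \(\bG\) be as in Theorem~\ref{thm:main}. We embed \(k\) in \(\R\) by the place at which \(\bG\) has rank one and we set \(L = k(\sqrt{-1}) \subset \CC\). So \(L\) is a CM-field which is dense in \(\CC\). Complex conjugation is written as a bar. Let \(\bU\) be the norm one torus of \(L/k\), so that \(\bU(\R)\) is the unit circle. The letter \(v\) always denotes a finite place of \(k\), and \(\Af\) is the ring of finite adeles of \(k\). For a \(k\)-group \(\bH\), we view \(\bH(k_v)\) as a subgroup of \(\bH(\Af)\). We write \([a,b] = aba^{-1}b^{-1}\).

Let \(\bH\) be a simply-connected absolutely almost simple \(k\)-group such that \(\bH(\R)\) is not compact. The \emph{arithmetic completion} \(\widehat{\bH}\) is the completion of \(\bH(k)\) for the topology in which the arithmetic subgroups form a neighborhood base of the unit. It is a metrizable locally compact group and it is functorial in \(\bH\). The closure of an arithmetic subgroup is its profinite completion, and this is an open subgroup of \(\widehat{\bH}\). Strong approximation gives an exact sequence
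\[ 1 \longrightarrow C(\bH) \longrightarrow \widehat{\bH} \xrightarrow{\ \pi\ } \bH(\Af) \longrightarrow 1 \]
in which \(C(\bH)\) is the congruence kernel \cite[Sections~2.2 and~3.4]{PR-survey}. The map \(\pi\) is open and proper. We abbreviate \(C = C(\bG)\). The following three facts are known.
\begin{enumerate}[label=(\Alph*)]
\item \label{fact:simple} The group \(\bG(k)\) is simple, see \cite[Chapter~9]{PR-book} and \cite[Section~3.5]{PR-survey}.
\item \label{fact:open} Every proper open subgroup of \(\bG(k_v)\) is compact~\cite{Prasad}.
\item \label{fact:metaplectic} If \(C\) is central in \(\widehat{\bG}\), then \(C\) is dual to the kernel of the restriction map \(H^2(\bG(\Af), \R/\Z) \to H^2(\bG(k), \R/\Z)\), where the first group is measurable cohomology. If \(\Af\) is replaced by the full adele ring, this kernel is dual to the group of roots of unity in \(k\). See \cite{PR-metaplectic} and \cite[Theorems~2 and~3]{PR-survey}.
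\end{enumerate}
The semisimple Lie group \(\bG(k \otimes_\Q \R)\) is connected and simply connected, so the two kernels in~\ref{fact:metaplectic} agree. As \(k\) is totally real, they have order two. To prove Theorem~\ref{thm:main}, it thus suffices to show that \(C\) is central.

\medskip
Suppose that \(\bH\) is a simply-connected simple \(k\)-group whose Dynkin diagram has no symmetries, and let \(\bH_0\) be its split form. Then \(\bH\) is given by a class in \(H^1(k, \Ad \bH_0)\). As in~\cite[Section~3]{KS}, the coboundary of this class in \(H^2(k, Z(\bH_0))\) is called the \emph{Brauer--Witt invariant} of \(\bH\).

\begin{proposition} \label{prop:splitting}
Let \(\bH\) be a simply-connected \(k\)-group which either has type \(F_4\), or has type \(B_3\) and a spin representation defined over \(k\). Then \(\bH\) splits over \(L\) and over every \(k_v\).
\end{proposition}

\begin{proof}
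In type \(F_4\), the center is trivial. In type \(B_3\), the Brauer--Witt invariant is the class in \(\Br_2(k)\) which obstructs the rationality of the spin representation~\cite{Tits-representations}. So the invariant vanishes in both cases, and the class of \(\bH\) comes from \(H^1(k, \bH_0)\). The sets \(H^1(k_v, \bH_0)\) are trivial by Kneser's theorem. Since \(L\) has no real place, \(H^1(L, \bH_0)\) is trivial by the Hasse principle \cite[Theorems~6.4 and~6.6]{PR-book}.
\end{proof}

\section{Lines and planes in the twistor space} \label{section:twistor}

We call an element of \(\bG(\R)\) a \emph{symmetry} if it is the geodesic symmetry at a point of the symmetric space. Its centralizer is a maximal compact subgroup, isomorphic to \(\Spin(9)\). Let \(T\) be a maximal torus of this subgroup. In suitable coordinates \cite[Appendix~C]{Knapp}, the roots of \(T\) are
\[ \pm \eps_i \pm \eps_j, \ \pm \eps_i \ \text{ (compact)}, \qquad \tfrac{1}{2}(\pm \eps_1 \pm \eps_2 \pm \eps_3 \pm \eps_4) \ \text{ (non-compact)}. \]
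We use the simple roots
\[ \alpha_1 = \eps_2 - \eps_3, \quad \alpha_2 = \eps_3 - \eps_4, \quad \alpha_3 = \eps_4, \quad \alpha_4 = \tfrac{1}{2}(\eps_1 - \eps_2 - \eps_3 - \eps_4). \]
Let \(u_0 \colon \bU(\R) \to T\) be the coroot of \(\eps_1\). It acts on the root space of \(\rho\) with weight \(2(\rho, \eps_1)\). Hence \(u_0(-1)\) is the symmetry we started with, and the centralizer of \(u_0\) in \(\bG(\R)\) is compact and connected.

The non-negative weights of \(u_0\) define a maximal parabolic subgroup \(P_0\) of \(\bG_\CC\). Let \(\cP\) be the \(k\)-variety of parabolic subgroups of this type and let \(x_0 \in \cP(\CC)\) be the point given by \(P_0\). Complex conjugation acts as \(-1\) on the roots, so \(P_0 \cap \overline{P_0}\) is the centralizer of \(u_0\). Therefore the orbit
\[ \cD = \bG(\R)\, x_0 \subset \cP(\CC) \]
is open, connected, and simply connected, and its points have compact stabilizers. It does not depend on our choices and is called the \emph{twistor space}. For \(x = g x_0 \in \cD\) with \(g \in \bG(\R)\), we set \(u_x = g u_0 g^{-1}\).

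By Proposition~\ref{prop:splitting}, the group \(\bG\) splits over \(L\). We call a point, a subvariety, or a parabolic subgroup \emph{rational} if it is defined over \(L\). The set
\[ \cX = \cD \cap \cP(L) \]
is dense in \(\cD\). Let \(x \in \cX\) have stabilizer \(P\). Over \(\CC\), the map \(u_x\) is the unique primitive central cocharacter of \(P \cap \overline{P}\) with positive weights on the unipotent radical of \(P\). So it is defined over both \(L\) and \(\R\), and we obtain a \(k\)-homomorphism \(u_x \colon \bU \to \bG\).

\medskip
Let \(S_1 \cong \operatorname{SL}_2\) and \(S_2 \cong \operatorname{SL}_3\) be the subgroups of \(\bG_\CC\) with simple roots \(\{\alpha_4\}\) and \(\{\alpha_3, \alpha_4\}\). Under the embedding \(\cP_\CC \subset \mathbb{P}^{25}\), the orbit \(F_m = S_m x_0\) is a linear subspace of dimension \(m\). The stabilizers of \(F_1\) and \(F_2\) are the maximal parabolic subgroups belonging to \(\alpha_3\) and \(\alpha_2\). We call the \(\bG(\CC)\)-translates of \(F_1\) \emph{lines} and those of \(F_2\) \emph{planes}, and we refer to both as \emph{flats}. Two distinct points of a flat lie on a unique line. This line is contained in the flat, and it is rational if the points are.

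Let \(F\) be a flat which meets \(\cD\) and let \(Q\) be its stabilizer. The stabilizer of \(x_0\) in \(\bG(\R)\) is a compact form of the Levi group of \(P_0\), so it acts transitively on the flags of flats through \(x_0\). Hence some element of \(\bG(\R)\) moves \(F\) to \(F_m\) and moves any given point of \(F \cap \cD\) to \(x_0\). In particular, \(Q \cap \overline{Q}\) is a Levi subgroup of \(Q\). Let \(\bS_F\) be its simple factor which acts non-trivially on \(F\), and let \(\bH_F\) be the product of \(\bS_F\) with the connected center of \(Q \cap \overline{Q}\). If \(F\) is rational, then \(\bS_F\) and \(\bH_F\) are \(k\)-groups.

\begin{proposition} \label{prop:flats}
Let \(F\) be a flat of dimension \(m\) and let \(x \in B_F = F \cap \cD\).
\begin{enumerate}[label=(\roman*)]
\item \label{item:ball} The group \(\bS_F\) is simply-connected, we have \(\bS_F(\R) \cong \SU(m,1)\), and \(B_F = \bS_F(\R)\, x\) is the complex ball of dimension \(m\).
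\item \label{item:datum} The group \(\bH_F\) is generated by \(\bS_F\) and the image of \(u_x\). The weights of \(u_x\) on \(\Lie \bH_F\) are \(0\) and \(\pm 1\). If \(F \subset F'\), then \(\bH_F \subset \bH_{F'}\).
\item \label{item:centralizer} If \(F\) is a line, then the connected centralizer \(\bZ_F\) of \(\bS_F\) is semisimple and is normalized by the image of \(u_x\). It is centralized by \(u_x(r)\) if and only if \(r^2 = 1\).
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that \(x = x_0\) and that the flats are \(F_1\) or \(F_2\), so that \(\bS_F = S_m\) over \(\CC\).

\ref{item:ball} As \(\alpha_3\) is compact and \(\alpha_4\) is not, \(\bS_F(\R) \cong \SU(m,1)\). This group has three orbits on \(F \cong \mathbb{P}^m(\CC)\): the ball around \(x_0\), its boundary, and its exterior. Boundary points have non-compact stabilizers. The exterior contains the \(T\)-fixed point of weight \(\frac{1}{2}(\eps_1 + \eps_2 + \eps_3 + \eps_4)\). The stabilizer of this point in \(\bG(\R)\) is not compact either, because the weight is orthogonal to a non-compact root. So only the ball lies in \(\cD\).

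\ref{item:datum} The other simple factor of \(Q \cap \overline{Q}\) has its simple roots among \(\alpha_1\) and \(\alpha_2\), which are orthogonal to \(\eps_1\). So \(u_0\) takes values in \(\bH_F\). It does not take values in \(\bS_F\), because \(\eps_1\) is not in the span of \(\alpha_3\) and \(\alpha_4\). This gives the first claim. The others follow from \(2(\alpha_3, \eps_1) = 0\), \(2(\alpha_4, \eps_1) = 1\), and \(S_1 \subset S_2\).

\ref{item:centralizer} The group \(\bZ_F\) is normalized by \(T\). Its roots are the roots strongly orthogonal to \(\alpha_4\), namely \(\pm(\eps_1 + \eps_i)\) and \(\eps_i - \eps_j\) for \(i, j \ge 2\). They form a system of type \(A_3\) which spans the orthogonal complement of \(\alpha_4\), so \(\bZ_F\) is semisimple. The weights of \(u_0\) on these root spaces are \(\pm 2\) and \(0\).
\end{proof}

Now let \(s \neq s'\) be two symmetries which lie in \(\bG(k)\), and let \(\bK\) be the centralizer of \(s\) in \(\bG\). The product \(s's\) is a transvection along a geodesic. As \(\bG(\R)\) has rank one, the Zariski closure \(\bA\) of \(\langle s's \rangle\) is a one-dimensional \(k\)-torus which splits over \(\R\) and is inverted by \(s\). Its centralizer is \(\bA \bM\), where
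\[ \bM = \bM(s,s') \]
denotes the derived group of this centralizer. By the restricted root decomposition of \(F_{4(-20)}\), the group \(\bM\) is a simply-connected \(k\)-group of type \(B_3\) which centralizes \(s\) and \(s'\). Moreover, \(\Lie \bK / \Lie \bM\) is the sum of the spin representation and the seven-dimensional representation of \(\bM\). The spin summand is an isotypic component, so it is defined over \(k\). By Proposition~\ref{prop:splitting}, the group \(\bM\) splits over \(L\) and over every \(k_v\). This has the effect that every rational geodesic lifts to a rational line.

\begin{proposition} \label{prop:geodesics}
There are a rational line \(F\) and a point \(x \in F \cap \cX\) such that \(u_x(-1) = s\) and \(s's \in \bS_F(k)\).
\end{proposition}

\begin{proof}
Let \(B\) be a Borel subgroup of \(\bM\) defined over \(L\). The \(k\)-group \(\bT_1 = B \cap \overline{B}\) has trivial unipotent radical because \(\bM(\R)\) is compact. So it is a maximal torus of \(\bM\), and it splits over \(L\). A Levi subsystem of type \(B_3\) in \(F_4\) is the orthogonal complement of a short root. Hence the centralizer of \(\bT_1\) in \(\bG\) has a derived group \(\bS\) of type \(A_1\) which contains \(\bA\).

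The symmetry \(s\) centralizes \(\bT_1\) and inverts \(\bA\), so it induces a non-trivial involution of \(\bS\). The connected fixed group is a one-dimensional \(k\)-torus \(\bT_2\). Then \(\bT = \bT_1 \bT_2\) is a maximal torus of \(\bK\), and \(\bS\) is the subgroup belonging to a pair of non-compact roots of \(\bT\). The Weyl group of \(\bK\) permutes the non-compact roots transitively. So we can take \(T = \bT(\R)\) above and choose the coordinates such that \(\bS = S_1\).

An element of the absolute Galois group of \(L\) fixes all cocharacters of \(\bT_1\) and preserves \(\bT_2\). It thus acts on the roots either trivially or as the reflection in \(\alpha_4\). It also preserves the roots of \(\bK\), whereas the reflection sends \(\eps_1\) to the non-compact root \(\eps_1 - \alpha_4\). Therefore \(\bT\) splits over \(L\). It follows that \(x = x_0\) and \(F = F_1\) are rational, and they have the required properties.
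\end{proof}

\section{Simple connectivity} \label{section:connectivity}

We call two points of \(\cX\) \emph{collinear} if they lie on a common line. The next theorem says that the collinearity graph becomes simply connected once the triangles contained in flats are filled in.

\begin{theorem} \label{thm:connectivity}
Let \(E\) be a group and let \(f\) be an \(E\)-valued function on the collinear pairs in \(\cX\). Suppose that
\begin{equation} \label{eq:cocycle} f(x,y) f(y,z) = f(x,z) \end{equation}
whenever \(x, y, z \in \cX\) lie in a common rational flat. Then \(f\) has a unique extension to \(\cX \times \cX\) which satisfies~\eqref{eq:cocycle} for all \(x, y, z \in \cX\).
\end{theorem}

A \emph{path} is a finite sequence in \(\cX\) in which consecutive points are collinear. Its \emph{holonomy} is the ordered product of the values of \(f\) along it.

We use the language of buildings~\cite{Abramenko-Brown}. The \emph{chambers} are the complex points of the variety \(\cB\) of Borel subgroups of \(\bG\). Let \(p \colon \cB \to \cP\) be the projection. It is constant on the panels of types \(\alpha_1\), \(\alpha_2\), \(\alpha_3\), and it maps each panel of type \(\alpha_4\) isomorphically onto a line. Two opposite chambers \(c\) and \(d\) lie in a unique apartment. We denote its image under \(p\) by \(\Sigma(c,d)\). This set consists of 24 points which depend algebraically on the pair \((c,d)\).

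The points of \(\Sigma(c,d)\) correspond to the short roots, which are the vertices of the regular 24-cell. The Weyl group acts transitively on the edges of this polytope and on its two-dimensional faces, which are triangles. One of these edges has its vertices in \(F_1\), and one of the triangles has its vertices in \(F_2\). So if \(c\) and \(d\) are rational, then all vertices are rational, every edge spans a rational line, and every triangle spans a rational plane. Any two vertices are joined by an edge path of length at most three. The two-skeleton of a convex polytope of dimension four is simply connected. Hence if in addition \(\Sigma(c,d) \subset \cD\), then the holonomy of an edge path in \(\Sigma(c,d)\) depends only on its end points.

We first show that apartments can be kept inside small open sets. Neighborhoods are taken in the analytic topology.

\begin{proposition} \label{prop:apartments}
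Let \(n \ge 1\) and let \(U\) be an open neighborhood of \(z \in \cP(\CC)\). Then \(z\) has a neighborhood \(V\) with the following property. For any rational chambers \(c_1, \ldots, c_n \in p^{-1}(V)\), there is a rational chamber \(d\) which is opposite to each \(c_i\) and satisfies \(\Sigma(c_i, d) \subset U\) for all \(i\).
\end{proposition}

\begin{proof}
Fix a rational point \(o \in \cP\) and a rational parabolic subgroup opposite to \(o\). The orbit \(O\) of \(o\) under its unipotent radical is Zariski open in \(\cP\). A cocharacter defined over \(L\) contracts \(O\) to \(o\), uniformly on compact sets.

Say that \(d\) is \emph{good} for \(c\) if the two chambers are opposite and \(\Sigma(c,d) \subset O\). This is a Zariski open condition on \((c,d)\). We claim that a good \(d\) exists whenever \(p(c) \in O\). Let \(d_0\) be opposite to \(c\) and let \(R\) be the unipotent radical of \(c\). For \(y \in \Sigma(c,d_0)\), the orbit \(Ry\) is a Bruhat cell. Its closure contains \(p(c)\), so it meets \(O\). As \(R\) is irreducible, some \(g \in R\) moves all 24 points into \(O\). Then \(\Sigma(c, g d_0) = g \Sigma(c,d_0) \subset O\), which proves the claim.

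Let \(V_0 \subset O\) be a compact neighborhood of \(o\). The rational chambers are Zariski dense in the irreducible variety \(\cB\). So for each tuple in \(p^{-1}(V_0)^n\), rational or not, some rational \(d\) is good for all its entries. The same \(d\) is good on a compact neighborhood of the tuple, and there the sets \(\Sigma(c_i,d)\) stay in a compact subset of \(O\). Since \(p^{-1}(V_0)^n\) is compact, we find a compact set \(U_0 \subset O\) such that the pair \((U_0, V_0)\) has the property asserted for \((U,V)\).

This property is invariant under \(\bG(L)\). Choose \(g_0 \in \bG(\CC)\) with \(g_0 o = z\). After applying a contraction in \(\bG(L)\) to both \(U_0\) and \(V_0\), we have \(g_0 U_0 \subset U\). As \(\bG\) splits over \(L\), the group \(\bG(L)\) is dense in \(\bG(\CC)\). For \(g \in \bG(L)\) close to \(g_0\), we still have \(g U_0 \subset U\), and \(V = g V_0\) is a neighborhood of \(z\).
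\end{proof}

\begin{proposition} \label{prop:local}
Let \(U \subset \cD\) be open. Each \(z \in U\) has an open neighborhood \(V \subset U\) such that
\begin{enumerate}[label=(\roman*)]
\item \label{item:join} any two points of \(V \cap \cX\) are joined by a path in \(U\) of length at most \(6\),
\item \label{item:fill} every closed path in \(V\) of length at most \(13\) has trivial holonomy.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose \(V\) by Proposition~\ref{prop:apartments} with \(n = 130\). For~\ref{item:join}, lift the two points to rational chambers \(c_1\) and \(c_2\), and join them to \(p(d)\) inside \(\Sigma(c_1,d)\) and \(\Sigma(c_2,d)\).

For~\ref{item:fill}, lift each step of the path to a pair of rational chambers in a panel of type \(\alpha_4\). Two rational chambers over the same point are joined by a rational gallery of length at most nine over that point, as the residue has type \(B_3\). So up to repetitions, the path is the image of a closed rational gallery of length at most 130. Let \(d\) be a chamber given by Proposition~\ref{prop:apartments} for the chambers of this gallery. For each such chamber \(c\), let \(\Phi(c)\) be the holonomy of an edge path in \(\Sigma(c,d)\) from \(p(d)\) to \(p(c)\).

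Let \(c\) and \(c'\) be consecutive chambers and let \(e\) be the projection of \(d\) to their common panel. Apartments are convex, so a minimal gallery from \(d\) to \(e\) lies in the apartment of \((c,d)\) as well as in the apartment of \((c',d)\). If \(\Psi\) is the holonomy of its image under \(p\), then
\[ \Phi(c) = \Psi \, f(p(e), p(c)) \quad \text{and} \quad \Phi(c') = \Psi \, f(p(e), p(c')). \]
The points \(p(e)\), \(p(c)\), \(p(c')\) lie on a rational line. Hence~\eqref{eq:cocycle} gives \(f(p(c), p(c')) = \Phi(c)^{-1} \Phi(c')\). The product of these elements around the gallery is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connectivity}]
As \(\cD\) is connected and \(\cX\) is dense, Proposition~\ref{prop:local}\,\ref{item:join} shows that any two points of \(\cX\) are joined by a path. This gives uniqueness. For existence, we need a map \(g \colon \cX \to E\) with
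\begin{equation} \label{eq:primitive} f(x,y) = g(x)^{-1} g(y) \end{equation}
for all collinear \(x\) and \(y\).

Applying Proposition~\ref{prop:local} twice, we find for each point of \(\cD\) open neighborhoods \(V \subset V'\) such that \(V'\) satisfies~\ref{item:fill} and the points of \(V \cap \cX\) are joined by paths in \(V'\) of length at most~6. Fix a base point in \(V \cap \cX\) and let \(g_V(x)\) be the holonomy of such a path from the base point to \(x\). By~\ref{item:fill}, the map \(g_V\) satisfies~\eqref{eq:primitive} for all collinear \(x, y \in V \cap \cX\).

If \(V\) and \(W\) are two of these sets, then \(x \mapsto g_V(x) g_W(x)^{-1}\) is constant along paths in \(V \cap W\). By~\ref{item:join}, it extends uniquely to a locally constant function on \(V \cap W\). These functions form a \v{C}ech cocycle on \(\cD\) with values in the discrete group \(E\). It is a coboundary because \(\cD\) is simply connected. So after multiplying the maps \(g_V\) on the left by locally constant functions, they glue to a map \(g \colon \cX \to E\). Every point of \(\cD\) then has a neighborhood in which~\eqref{eq:primitive} holds.

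Finally, let \(x, y \in \cX\) lie on a rational line \(F\). The disk \(B_F\) is connected and its rational points are dense. So \(x\) and \(y\) are joined by a path in \(B_F\) each of whose steps satisfies~\eqref{eq:primitive}. By~\eqref{eq:cocycle}, the pair \((x,y)\) satisfies it, too.
\end{proof}

\section{The Galois action on the arithmetic completion} \label{section:galois}

In this section we lift a second copy of \(\bG(k)\) from \(\bG(\Af)\) to \(\widehat{\bG}\).

\begin{theorem} \label{thm:lift}
Let \(x \in \cX\) and \(r \in \bU(k_v)\). There is a homomorphism \(\theta \colon \bG(k) \to \widehat{\bG}\) such that
\begin{enumerate}[label=(\roman*)]
\item \label{item:projection} \(\pi(\theta(\gamma)) = u_x(r) \, \gamma \, u_x(r)^{-1}\) for all \(\gamma \in \bG(k)\),
\item \label{item:fixed} \(\theta(\gamma) = \gamma\) if \(\gamma x = x\),
\item \label{item:dense} for every rational flat \(F\) through \(x\), the closure of \(\theta(\bS_F(k))\) contains \(\bS_F(k)\).
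\end{enumerate}
\end{theorem}

In the rest of this section, all flats are rational and meet \(\cD\). To \(y \in B_F\) we assign the homomorphism \(\CC^* \to \bH_F(k \otimes_\Q \R)\) which is \(t \mapsto u_y(t/\overline{t})\) at the distinguished real place and trivial at the others. By Proposition~\ref{prop:flats}, and because \(u_y(-1)\) is a symmetry, this makes \((\mathbf{R}_{k/\Q} \bH_F, B_F)\) a Shimura datum of type \(A\). The center of \(\bH_F\) is compact at all real places, so the Shimura variety of infinite level has the complex points
\[ \Sh_F(\CC) = \bH_F(k) \backslash (B_F \times \bH_F(\Af)). \]
We let \(\bH_F(\Af)\) act from the left by \(g [y, g'] = [y, g' g^{-1}]\). Each \(y \in B_F \cap \cX\) is a special point which comes from the torus \(\mathbf{R}_{k/\Q} \bU\) by means of \(u_y\). The reflex field of this torus datum is \(L\) and its reflex norm is \(a \mapsto a/\overline{a}\).

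The variety \(\Sh_F\) has a canonical model \cite[2.7.21]{Deligne}. Extending scalars to \(L\), we obtain a semilinear action of \(\Aut(\CC/L)\) on the complex scheme \(\Sh_F\) with the following properties \cite[Sections~12 and~13]{Milne-intro}.
\begin{enumerate}[label=(\alph*)]
\item \label{sh:hecke} The action commutes with \(\bH_F(\Af)\).
\item \label{sh:functorial} If \(\gamma \in \bG(k)\) and \(\gamma F \subset F'\), then the morphism \(\Sh_F \to \Sh_{F'}\) given by \([y,g] \mapsto [\gamma y, \gamma g \gamma^{-1}]\) is equivariant.
\item \label{sh:reciprocity} If \(\sigma\) restricts to the Artin symbol of a finite idele \(a\) of \(L\), then \(\sigma [y,1] = [y, u_y(a/\overline{a})]\) for all \(y \in B_F \cap \cX\).
\end{enumerate}
The normalization of the Artin symbol will not matter. By Hilbert~90, we have \(r = a/\overline{a}\) for some \(a \in (L \otimes_k k_v)^*\). So we can fix one \(\sigma \in \Aut(\CC/L)\) such that \(\sigma[y,1] = [y, u_y(r)]\) for all \(F\) and all \(y \in B_F \cap \cX\).

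\begin{proposition} \label{prop:cocycle}
There are elements \(f_F(y,z) \in \widehat{\bS}_F\) for all flats \(F\) and all \(y, z \in B_F \cap \cX\) such that
\begin{enumerate}[label=(\roman*)]
\item \label{item:f-cocycle} \(f_F\) satisfies~\eqref{eq:cocycle} and \(\pi(f_F(y,z)) = u_y(r) u_z(r)^{-1}\),
\item \label{item:f-functorial} if \(\gamma \in \bG(k)\) and \(\gamma F \subset F'\), then the map \(j \colon \widehat{\bS}_F \to \widehat{\bS}_{F'}\) induced by conjugation with \(\gamma\) sends \(f_F(y,z)\) to \(f_{F'}(\gamma y, \gamma z)\),
\item \label{item:f-dense} for each \(y\), the set \(\{ f_F(y, \gamma y) \gamma \colon \gamma \in \bS_F(k) \}\) is dense in \(\widehat{\bS}_F\).
\end{enumerate}
\end{proposition}

\begin{proof}
For a neat arithmetic subgroup \(\Lambda \le \bS_F(k)\), the quotient \(\Lambda \backslash B_F\) is a smooth quasi-projective variety. By the Riemann existence theorem, its \'etale fundamental group is \(\widehat{\Lambda}\). Let \(\widehat{Y}_F\) be the inverse limit of these varieties over all \(\Lambda\), and let \(Y_F\) be the limit over the congruence subgroups. Then \(Y_F\) is the connected component of \(\Sh_F\) which contains the points \([y,1]\). The scheme \(\widehat{Y}_F\) is connected and has no non-trivial finite \'etale covering, and \(\widehat{Y}_F \to Y_F\) is a pro-\'etale Galois covering with group \(C(\bS_F)\). Each \(y \in B_F\) defines a point of \(\widehat{Y}_F\), again denoted by \(y\). The action of \(\bS_F(k)\) on \(B_F\) extends to an action of \(\widehat{\bS}_F\) on \(\widehat{Y}_F\) which covers the action of \(\bS_F(\Af)\) on \(Y_F\). Consequently:
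\begin{itemize}
\item[(\(\ast\))] For \(g \in \bS_F(\Af)\), every automorphism of \(\widehat{Y}_F\) which covers \(g\) is induced by exactly one element of \(\pi^{-1}(g)\).
\end{itemize}

Let \(y \in B_F \cap \cX\). The semilinear automorphism \(u_y(r) \circ \sigma\) of \(\Sh_F\) fixes \([y,1]\), so it preserves \(Y_F\). It lifts to a unique semilinear automorphism \(\sigma_y\) of the universal covering \(\widehat{Y}_F\) which fixes \(y\). The maps \(u_y\) and \(u_z\) are conjugate under \(\bS_F(\R)\), so they agree modulo \(\bS_F\) and \(u_y(r) u_z(r)^{-1}\) lies in \(\bS_F(\Af)\). The automorphism \(\sigma_y \sigma_z^{-1}\) covers this element. Let \(f_F(y,z)\) be the lift given by~(\(\ast\)). Then~\ref{item:f-cocycle} holds by construction.

In the situation of~\ref{item:f-functorial}, the map \(y \mapsto \gamma y\) induces a \(j\)-equivariant morphism \(\iota \colon \widehat{Y}_F \to \widehat{Y}_{F'}\). By~\ref{sh:functorial} and because \(u_{\gamma y} = \gamma u_y \gamma^{-1}\), the morphisms \(\iota \sigma_y\) and \(\sigma_{\gamma y} \iota\) have the same projection to \(Y_{F'}\). They agree at \(y\) and \(\widehat{Y}_F\) is connected, so they are equal. Hence
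\[ j(f_F(y,z)) \circ \iota = \iota \sigma_y \sigma_z^{-1} = \sigma_{\gamma y} \sigma_{\gamma z}^{-1} \iota = f_{F'}(\gamma y, \gamma z) \circ \iota. \]
The two group elements have the same image under \(\pi\), and \(C(\bS_{F'})\) acts freely on \(\widehat{Y}_{F'}(\CC)\). So they coincide.

For~\ref{item:f-dense}, let \(g \in \widehat{\bS}_F\). By~\ref{sh:hecke}, the automorphism \(\sigma_y g \sigma_y^{-1}\) covers \(u_y(r) \pi(g) u_y(r)^{-1}\). Let \(\theta_F(g)\) be the lift given by~(\(\ast\)). This defines a group automorphism \(\theta_F\) of \(\widehat{\bS}_F\). Let \(K \le \bS_F(\Af)\) be a neat compact open subgroup and set \(K' = u_y(r) K u_y(r)^{-1}\). On the open subgroup \(\pi^{-1}(K)\), the map \(\theta_F\) is the isomorphism of \'etale fundamental groups induced by the isomorphism of schemes \(K \backslash Y_F \to K' \backslash Y_F\). Therefore \(\theta_F\) is continuous, and \(\theta_F(\bS_F(k))\) is dense.

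For \(\gamma \in \bS_F(k)\), both \(\gamma \sigma_y \gamma^{-1}\) and \(\sigma_{\gamma y}\) cover \(u_{\gamma y}(r) \circ \sigma\) and fix \(\gamma y\), so they are equal. Thus \(\sigma_y \gamma \sigma_y^{-1} = \sigma_y \sigma_{\gamma y}^{-1} \gamma\). By~(\(\ast\)), we get \(\theta_F(\gamma) = f_F(y, \gamma y) \gamma\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
For collinear \(y, z \in \cX\), let \(f(y,z) \in \widehat{\bG}\) be the image of \(f_F(y,z)\), where \(F\) is a flat containing both points. If \(y = z\), this is the unit. If \(y \neq z\), every such flat contains the line through \(y\) and \(z\). So by Proposition~\ref{prop:cocycle}\,\ref{item:f-functorial} with \(\gamma = 1\), the element does not depend on \(F\). Hence \(f\) satisfies the assumption of Theorem~\ref{thm:connectivity}, and we extend it to \(\cX \times \cX\). For \(\gamma \in \bG(k)\), the identities
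\[ f(\gamma y, \gamma z) = \gamma f(y,z) \gamma^{-1} \quad \text{and} \quad \pi(f(y,z)) = u_y(r) u_z(r)^{-1} \]
hold for collinear pairs. By the uniqueness of the extension, they hold for all pairs. Now set \(\theta(\gamma) = f(x, \gamma x) \gamma\). Then
\[ \theta(\gamma) \theta(\gamma') = f(x, \gamma x) f(\gamma x, \gamma \gamma' x) \gamma \gamma' = \theta(\gamma \gamma'). \]
Property~\ref{item:projection} follows from \(u_{\gamma x} = \gamma u_x \gamma^{-1}\), property~\ref{item:fixed} from \(f(x,x) = 1\), and property~\ref{item:dense} from Proposition~\ref{prop:cocycle}\,\ref{item:f-dense}.
\end{proof}

\section{Centrality of the congruence kernel} \label{section:centrality}

The group \(\bM(s,s')\) is compact at all real places, so its \(k\)-points are discrete in \(\widehat{\bG}\). Nevertheless, the two symmetries have a large common centralizer in \(\widehat{\bG}\).

\begin{proposition} \label{prop:centralizers}
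Let \(s \neq s'\) be symmetries in \(\bG(k)\) and set \(\bM = \bM(s,s')\). Then every element of \(\bM(k_v)\) has a preimage in \(\widehat{\bG}\) which commutes with \(s\) and \(s'\).
\end{proposition}

\begin{proof}
Let \(Z \le \bG(\Af)\) be the image of the centralizer of \(\{s,s'\}\) in \(\widehat{\bG}\). It is closed because \(\pi\) is proper, and it contains \(\bM(k)\). By weak approximation, \(\bM(k)\) is dense in \(\bM(k_v)\). So \(Z \cap \bM(k_v)\) is normal in \(\bM(k_v)\). As \(\bM\) is simply-connected and \(k_v\)-split, every proper normal subgroup of \(\bM(k_v)\) is central. It thus suffices to find a non-central element of \(\bM(k_v)\) in \(Z\).

Choose \(F\) and \(x\) by Proposition~\ref{prop:geodesics}. The semisimple group \(\bZ_F\) centralizes \(s's\), so \(\bZ_F \subset \bM\). Pick \(r \in \bU(k_v)\) with \(r^2 \neq 1\) and let \(\theta\) be given by Theorem~\ref{thm:lift}. Let \(h \in \bZ_F(k)\). It commutes with \(s\) and with \(\bS_F(k)\). Hence \(\theta(h)\) commutes with \(\theta(s)\) and with the closure of \(\theta(\bS_F(k))\). We have \(\theta(s) = s\) because \(s = u_x(-1)\) fixes \(x\), and the closure contains \(s's\). It follows that \(Z\) contains
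\[ \pi(\theta(h) h^{-1}) = [u_x(r), h]. \]
This adele is trivial at all places other than \(v\), so it lies in \(\bZ_F(k_v) \subset \bM(k_v)\).

Suppose that it is central in \(\bM(k_v)\) for every \(h\). The center of \(\bM\) is finite and \(\bZ_F(k)\) is Zariski dense in the connected group \(\bZ_F\). So \(u_x(r)\) centralizes \(\bZ_F\), which contradicts Proposition~\ref{prop:flats}\,\ref{item:centralizer}.
\end{proof}

Since \(\cX\) is dense in \(\cD\), the group \(\bG(k)\) contains infinitely many symmetries. From now on, we fix two of them, \(s\) and \(s'\), and we let \(\bK\), \(\bA\), and \(\bM\) be the associated groups from Section~\ref{section:twistor}. Letting a second symmetry converge to a \(C\)-conjugate of \(s\), we obtain information on the congruence kernel.

\begin{proposition} \label{prop:limit}
Let \(c \in C\). Every \(h \in \bM(k_v)\) has a preimage in \(\widehat{\bG}\) which commutes with \(s\) and \(c s c^{-1}\).
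\end{proposition}

\begin{proof}
Let \(a \in \bA(k_v)\) have infinite order. If \(X\) is a weight vector of \(\bA\) in \(\Lie \bG\) with non-trivial weight \(\chi\), over an algebraic closure of \(k_v\), then \(\Lie \bK\) contains \(X + \Ad(s) X\). This vector and its image under \(\Ad(a)\) span a space containing \(X\), because \(\chi(a)^2 \neq 1\). Hence
\[ \Lie \bG = \Lie \bK + \Lie \bA + \Ad(a) \Lie \bK, \]
and the product map \(\bK(k_v) \times \bA(k_v) \times \bK(k_v) \to \bG(k_v)\) is a submersion at \((1,a,1)\).

For a neighborhood \(W\) of the unit in \(\bK(k_v)\), let \(\Omega_W \subset \bG(k_v)\) be the interior of the set of all \(\kappa a \kappa'\) with \(\kappa \in W\), \(\kappa' \in \bK(k_v)\), and \(a \in \bA(k_v)\) of infinite order. All non-trivial elements of \(\bA(k_v)\) near the unit have infinite order, so they lie in \(\Omega_W\). Thus the unit is in the closure of \(\Omega_W\). The projection \(\widehat{\bG} \to \bG(k_v)\) is open, so \(c\) is in the closure of the preimage of \(\Omega_W\). As \(\bG(k)\) is dense in \(\widehat{\bG}\), we find a sequence \(\delta_i \in \bG(k)\) which converges to \(c\) in \(\widehat{\bG}\) and can be written in \(\bG(k_v)\) as \(\delta_i = \kappa_i a_i \kappa_i'\), where \(\kappa_i \to 1\) and \(a_i\) has infinite order.

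The symmetry \(s_i = \delta_i s \delta_i^{-1} \in \bG(k)\) satisfies \(s_i s = \kappa_i a_i^2 \kappa_i^{-1}\) in \(\bG(k_v)\). So \(s_i \neq s\), and \(\bM(s,s_i) = \kappa_i \bM \kappa_i^{-1}\) over \(k_v\). By Proposition~\ref{prop:centralizers}, the element \(\kappa_i h \kappa_i^{-1}\) has a preimage \(z_i \in \widehat{\bG}\) which commutes with \(s\) and \(s_i\). Since \(\pi\) is proper, a subsequence of the \(z_i\) converges. The limit lies over \(h\) and commutes with \(s\) and with \(\lim s_i = c s c^{-1}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(N\) be an open normal subgroup of \(C\) which is normalized by \(s\). The set
\[ C_N = \{ c \in C \colon [c,s] \in N \} \]
is the preimage of the fixed group of \(s\) in \(C/N\), so it is an open subgroup of \(C\). Let \(N'\) be the intersection of its \(C\)-conjugates. We claim that \(N'\) is normal in \(\widehat{\bG}\).

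Let \(h \in \bM(k_v)\). By Proposition~\ref{prop:limit}, it has a preimage \(z\) which commutes with \(s\). For \(c \in C_N\), it also has a preimage \(z'\) which commutes with \([c,s]\). Writing \(z = z'c'\) with \(c' \in C\), we get
\[ [z^{-1} c z, s] = z^{-1} [c,s] z = c'^{-1} [c,s] c' \in N. \]
So \(z^{-1} C_N z \subset C_N\), with equality because both groups have the same index in \(C\). Thus \(z\) normalizes \(N'\).

The normalizer of \(N'\) in \(\widehat{\bG}\) contains \(C\). It is open, because it contains every open normal subgroup \(W\) of the profinite completion of \(\bG(\mathcal{O}_k)\) with \(W \cap C \subset N'\). Its image in \(\bG(\Af)\) is therefore an open subgroup which contains the non-compact group \(\bM(k_v)\) for every \(v\). By~\ref{fact:open}, the image contains every \(\bG(k_v)\), so it equals \(\bG(\Af)\). This proves the claim.

By~\ref{fact:simple}, the group \(\bG(k)\) acts trivially on the finite group \(C/N'\). For \(c \in C\) and \(\gamma \in \bG(k)\), we thus have \([c,\gamma] \in N' \subset C_N\), which means \([[c,\gamma],s] \in N\). The groups \(N\) have trivial intersection, so \(s\) commutes with all commutators \([c,\gamma]\). The set of these commutators is invariant under conjugation by \(\bG(k)\). Its centralizer in \(\bG(k)\) is therefore a non-trivial normal subgroup, hence equal to \(\bG(k)\). It follows that
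\[ [c, \gamma \gamma'] = [c,\gamma] \, \gamma [c,\gamma'] \gamma^{-1} = [c,\gamma] [c,\gamma']. \]
So \(\gamma \mapsto [c,\gamma]\) is a homomorphism from an infinite simple group to a profinite group, and it must be trivial. Thus \(C\) commutes with the dense subgroup \(\bG(k)\) and is central. We saw in Section~\ref{section:preliminaries} that it then has order two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profinite}]
Let \(\bG_0\) be the split \(k\)-group of type \(F_4\). By Proposition~\ref{prop:splitting}, we have \(\bG \cong \bG_0\) over every \(k_v\). For almost all \(v\), the two groups of integral points are hyperspecial, hence conjugate. So \(\bG(\Af) \cong \bG_0(\Af)\). Both \(\bG\) and \(\bG_0\) have CSP, the latter by~\cite{Matsumoto}. Consequently, every sufficiently small compact open subgroup of \(\bG_0(\Af)\) is the profinite completion of a torsion-free arithmetic subgroup of \(\bG\), and also of one of \(\bG_0\). This proves~\ref{item:chevalley}.

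If \(k \neq \Q\), then the arithmetic subgroups of \(\bG\) are uniform lattices in \(F_{4(-20)}\), hence hyperbolic. So~\ref{item:hyperbolic} is the case of a real quadratic field.

For~\ref{item:many}, let \(k \neq \Q\) be totally real of degree at least \(m\) and without non-trivial automorphisms. By \cite[Theorem~6.6]{PR-book}, each real place of \(k\) is the place of rank one for some \(\bG\) as in Theorem~\ref{thm:main}. All these groups have the same finite adele group, so they contain arithmetic subgroups with isomorphic profinite completions. By Mostow rigidity, abstractly commensurable lattices have the same adjoint trace field in \(\R\). But the real embeddings of \(k\) have pairwise different images.
\end{proof}

\section{The other groups of rank one} \label{section:other}

We close by pointing out where the proof uses type \(F_4\). Two properties of the twistor space were needed. First, all two-dimensional faces of the polytope \(\Sigma(c,d)\) belong to Shimura varieties. This made the Galois cocycle of Proposition~\ref{prop:cocycle} satisfy the assumption of Theorem~\ref{thm:connectivity}. Second, \(u_x\) acts non-trivially on the centralizer \(\bZ_F\) of a line. This produced the new elements in Proposition~\ref{prop:centralizers}.

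For \(\Spin(2n,1)\), the polytope of the twistor space is a cube. Its square faces belong to subgroups of type \(\Spin(4,1)\), which have no Shimura varieties. So the first property fails, in accordance with Millson's theorem~\cite{Millson}. For \(\SU(n,1)\) acting on the ball, the polytope is a simplex and the first property holds. But \(u_x\) centralizes \(\bZ_F\), in accordance with Kazhdan's theorem~\cite{Kazhdan}.

For \(\operatorname{Sp}(n,1)\) with \(n \ge 2\), the twistor space is an open subset of \(\mathbb{P}^{2n+1}(\CC)\) and the polytope is a cross-polytope. Its triangles belong to subgroups of type \(\SU(2,1)\), so the first property holds again. But here, too, \(u_x\) centralizes \(\bZ_F\). Our method therefore does not decide the congruence subgroup problem for quaternionic hyperbolic lattices.

\end{document}
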